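\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\AA{{\mathbb A}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\kk{{\Bbbk}}
\def\oo{{\mathfrak o}}
\def\Sn{{\mathfrak S}_n}
\def\OO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\cY{{\mathcal Y}}

\def\Gr{\operatorname{Gr}}
\def\ini{\operatorname{in}}
\def\New{\operatorname{New}}
\def\ord{\operatorname{ord}}
\def\Proj{\operatorname{Proj}}
\def\sgn{\operatorname{sgn}}
\def\Spec{\operatorname{Spec}}
\def\wid{\operatorname{wd}}

\begin{document}

\title[Normal toric degenerations of Hilbert schemes]{Normal toric degenerations of Hilbert schemes of points on surfaces}
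\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when the Hilbert scheme of $n\ge2$ points on a smooth complex projective surface degenerates to a normal toric variety, and prove that this happens if and only if the surface is rational. For a class of surfaces that contains all toric surfaces and all del Pezzo surfaces of degree at least four, we obtain such a degeneration for every polarization. It comes from an explicit monomial order whose value semigroup is finitely generated and saturated. In contrast, the $n$th symmetric power of a surface has no normal toric degeneration for $n\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Degenerations to normal toric varieties are known for flag and Schubert varieties~\cite{Cal}, for spherical varieties~\cite{AB}, and for many compactifications of cluster varieties~\cite{GHKK}. The general mechanism was described by Anderson~\cite{And}: if a valuation of full rank on a homogeneous coordinate ring has a finitely generated value semigroup, then the variety degenerates to the toric variety of this semigroup. The limit is normal when the semigroup is saturated. Harada and Kaveh~\cite{HK} showed that the same data produce a completely integrable system. As both papers point out, the difficulty is to establish finite generation.

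Here we treat the Hilbert scheme $S^{[n]}$ of $n\ge2$ points on a smooth complex projective surface $S$. The closest earlier work is by Cavey~\cite{Cav}, who computed the value semigroup of a lexicographic valuation for $(\C^2)^{[n]}$ and bounded the corresponding Newton--Okounkov bodies for toric surfaces; see also~\cite{CGOT}. These semigroups are in general not finitely generated. As far as we know, the existence of a normal toric degeneration for general $n$ was open already for $S=\PP^2$. We prove that (i)~$S^{[n]}$ has a normal toric degeneration if and only if $S$ is rational; (ii)~if $S$ is toric or a del Pezzo surface of degree at least four, there is one for every polarization of $S^{[n]}$; (iii)~for $n\ge3$ the symmetric power $S^{(n)}$ never has one.

The construction can be seen in the case of the plane. Sections of a line bundle on $(\PP^2)^{[n]}$ are symmetric or alternating polynomials in $n$ points $(x_i,y_i)$ that have bounded degree in each point and vanish to a prescribed order $d$ when two points collide. Fix an irrational number $\alpha$, and compare monomials $\prod_i x_i^{a_i}y_i^{b_i}$ lexicographically by the sequences $(a_1+\alpha b_1,\dots,a_n+\alpha b_n)$. We show that for $d>0$ the leading exponents of sections of the $k$th power of the bundle are exactly the lattice points of $k\Delta$, where $\Delta$ is a rational polytope.

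The irrationality of $\alpha$ is used twice. First, if the bound on the degree is dropped, the leading exponents fill an \emph{open\/} cone. On this cone, Frobenius splitting shows that the least degree needed to realize a given leading exponent is a convex and locally piecewise linear function. Second, the walls of the cone are irrational, and Diophantine approximation shows that a polynomial of bounded degree with a high order of vanishing cannot have its leading exponent close to a wall. Hence only finitely many linear pieces matter.

Section~\ref{prelim} states the problem in terms of Laurent polynomials. A general sufficient condition for the leading exponents to be described by a rational polytope is proved in Section~\ref{maincond}. In Section~\ref{hilb} we verify it for a class of surfaces that we call admissible, which gives~(ii). Statements~(i) and~(iii) are proved in Sections~\ref{rational} and~\ref{sympow}, respectively.

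\section{Statement of the problem}\label{prelim}

A {\it normal toric degeneration\/} of a complex projective variety $Y$ is a flat projective morphism $\cY\to\AA^1$ that is trivial with fiber $Y$ over $\AA^1\setminus\{0\}$ and whose scheme-theoretic fiber over $0$ is a normal toric variety. It is a degeneration of the polarized variety $(Y,L)$ if a positive multiple of $L$ is the restriction of a relatively ample line bundle on $\cY$.

Let $\Lambda$ be a lattice with a translation invariant total order $\prec$. For a nonzero Laurent polynomial $f=\sum c_mz^m\in\C[\Lambda]$, we write $\New f\subset\Lambda_\R$ for its Newton polytope and $\ini f\in\Lambda$ for its largest exponent. Consider a graded algebra $R=\bigoplus_{k\ge0}R_k$ in which $R_0=\C$, each $R_k$ is a finite-dimensional subspace of $\C[\Lambda]$, and the product is that of Laurent polynomials. The set $\ini R_k$ of leading exponents of nonzero elements of $R_k$ has cardinality $\dim R_k$. We say that $R$ is {\it polytopal\/} with respect to $\prec$ if there exists a rational polytope $\Delta\subset\Lambda_\R$, possibly empty, such that
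\begin{equation}\label{polytopal}
\ini R_k=k\Delta\cap\Lambda\qquad\text{for all $k\ge1$}.
\end{equation}
The next statement is a form of~\cite[Proposition~5.1]{And}. We include the argument because our orders are not lexicographic orders on $\Z^r$.

\begin{proposition}\label{rees}
If the section ring of an ample line bundle $L$ on $Y$ is isomorphic to a polytopal algebra $R$, then $(Y,L)$ has a normal toric degeneration to the toric variety of $\Delta$.
\end{proposition}

\begin{proof}
By Gordan's lemma, the semigroup $\Gamma$ of lattice points in the cone over $\{1\}\times\Delta$ is finitely generated. Choose finitely many $f_i\in R_{k_i}$ such that the pairs $(k_i,\ini f_i)$ generate it. The differences between $\ini f_i$ and the other exponents of $f_i$ form a finite set of positive elements of $\Lambda$. Its convex hull does not contain $0$, so some integral linear form $\omega$ is positive on it.

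Products of the $f_i$, one for each element of $\Gamma$, form a basis of $R$. In each of them the leading term is the only term of highest $\omega$-degree. Hence the graded ring associated with the filtration of $R$ by $\omega$-degree is the normal ring $\C[\Gamma]$. The required family is $\Proj$ of the Rees algebra of this filtration, which is generated over $\C[t]$ by the elements $t^{\omega(\ini f_i)}f_i$.
\end{proof}

From now on $S$ is a smooth projective surface and $n\ge2$. The Hilbert scheme $S^{[n]}$ is smooth and projective of dimension $2n$, and the same holds in smooth projective families of surfaces~\cite{Fo1}. A divisor $D$ on $S$ defines a class on $S^{(n)}=S^n/\Sn$, whose pullback to $S^{[n]}$ is denoted $D_n$. Let $E$ be the class of the determinant of the tautological bundle $\OO_S^{[n]}$, so that $-2E$ is the class of the divisor of nonreduced subschemes. If $S$ is rational, every line bundle on $S^{[n]}$ has the form $L=D_n+dE$ with $d\in\Z$, see~\cite{Fo2}. The number $d$ is the degree of $L$ on a general positive-dimensional fiber of $S^{[n]}\to S^{(n)}$, so $d\ge1$ if $L$ is ample.

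The following description of sections is standard, cf.~\cite{Hai,Cav}.

\begin{proposition}\label{sections}
For $d\ge0$, the space $H^0(S^{[n]},D_n+dE)$ is identified with the space of functions $f\in H^0(S,D)^{\otimes n}\subset\C(S^n)$ that satisfy $\sigma f=\sgn(\sigma)^df$ for all $\sigma\in\Sn$ and have multiplicity at least $d$ at the generic point of each pairwise diagonal. These identifications are compatible with products.
\end{proposition}

\begin{proof}
Take the open subset of $S^n$ where at most one pair of points coincides, and let $W$ be its blow-up along the diagonals, with exceptional divisor $G$. Then $W/\Sn$ is an open subset of $S^{[n]}$ whose complement has codimension at least two, see~\cite[\S6]{Bea}. Evaluation at the $n$ points maps the pullback of $\OO_S^{[n]}$ to $\OO_W^{\oplus n}$, and the determinant of this map has divisor $G$. Thus $E$ pulls back to the equivariant line bundle $\OO_W(-G)\otimes\sgn$. The claim follows by taking invariant sections on $W$.
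\end{proof}

Put $M=\Z^2$, $T=\Spec\C[M]$ and $\Lambda=M^n$. We write $z^m=x^ay^b$ for $m=(a,b)\in M$, and $z_i=(x_i,y_i)$ for the coordinates on the $i$th factor of $T^n$. If $T$ is an open subset of $S$ and $D$ is disjoint from $T$, then Proposition~\ref{sections} realizes $R_k=H^0(S^{[n]},kL)$ inside $\C[\Lambda]$. The problem is to find an order on $\Lambda$ for which $R$ is polytopal.

In the two examples below, $S=\PP^1\times\PP^1$, $n=2$, and the order is lexicographic with $x_1\succ x_2\succ y_1\succ y_2$. Up to inverting the variables, this is the order used in~\cite{Cav}.

\begin{example}\label{goodex}
Let $D$ correspond to the square $[0,1]^2$ and let $L=D_2+E$. This bundle defines the birational morphism $S^{[2]}\to\Gr(2,4)$ that sends a subscheme of the quadric $S\subset\PP^3$ to the line it spans. Hence $R$ is the Pl\"ucker algebra generated by the maximal minors of the matrix with rows $(x_iy_i,x_i,y_i,1)$, $i=1,2$. Their leading monomials are
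\[
x_1y_1x_2,\quad x_1y_1y_2,\quad x_1y_1,\quad x_1y_2,\quad x_1,\quad y_1.
\]
The homogeneous relations between these monomials are generated by the single relation $(x_1y_1y_2)(x_1)=(x_1y_1)(x_1y_2)$. So they generate a normal ring with the same Hilbert function as $R$, and $R$ is polytopal. We recover the Gelfand--Tsetlin degeneration of $\Gr(2,4)$.
\end{example}

\begin{example}\label{badex}
Now let $D$ correspond to $[0,2]^2$, and again let $L=D_2+E$. The polynomial $(y_1-y_2)^{k-1}(x_1y_2^k-x_2y_1^k)$ belongs to $R_k$ and has leading monomial $x_1y_1^{k-1}y_2^k$. If the semigroup of pairs $(k,\ini f)$, $0\ne f\in R_k$, were finitely generated, its cone would be closed. Then $y_1^ky_2^k$ would be the leading monomial of some $f\in R_k$ with $k\ge1$. Such an $f$ does not depend on $x_1$, nor, by symmetry, on $x_2$. Therefore it is the product of $(y_1-y_2)^k$ and a symmetric polynomial with leading monomial $y_2^k$, which is impossible. So the semigroup is not finitely generated.
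\end{example}

\section{Sufficient condition for an algebra to be polytopal}\label{maincond}

In this section $(\Lambda,\prec)$ is an arbitrary ordered lattice. For a finite field $\kk$ and a power $q$ of $|\kk|$, define a $\kk$-linear map $\varphi_q\colon\kk[\Lambda]\to\kk[\Lambda]$ by
\[
\varphi_q\Big(\sum_m c_mz^m\Big)=\sum_m c_{qm}z^m.
\]
This is the standard Frobenius splitting of the torus. It satisfies
\begin{equation}\label{projection}
\varphi_q(f^qh)=f\varphi_q(h).
\end{equation}

Let $\oo\subset\C$ be a finitely generated subring. Its quotients by maximal ideals are finite fields, which we call its residue fields, and every nonzero element of $\oo$ remains nonzero in one of them. Suppose that for each $k\ge1$ we are given a system of homogeneous linear equations over $\oo$ on the coefficients of a Laurent polynomial. If $\kk$ is $\C$ or a residue field of $\oo$, let $A_k(\kk)\subset\kk[\Lambda]$ be the space of solutions, and put $A_k=A_k(\C)$. We call the sequence $(A_k)$ {\it split\/} if $A_k(\kk)A_l(\kk)\subset A_{k+l}(\kk)$ for all these fields, and
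\[
\varphi_q(A_{qk}(\kk))\subset A_k(\kk)
\]
for every residue field $\kk$ and every power $q$ of $|\kk|$.

\begin{theorem}\label{criterion}
Let $(A_k)$ be a split sequence and $Q\subset\Lambda_\R$ a rational polytope. For $k\ge1$ let $R_k$ be the space of elements of $A_k$ with all exponents in $kQ$. Assume that there exist an open convex cone $C\subset\Lambda_\R$ and a compact set $Z\subset C$ such that for every $k\ge1$

{\rm (i)} each point of $C\cap\Lambda$ is the leading exponent of an element of $A_k$;

{\rm (ii)} $\ini R_k\subset kZ$.

\noindent Then $R=\C\oplus\bigoplus_{k\ge1}R_k$ is polytopal.
\end{theorem}

\begin{proof}
For $\gamma=(k,\xi)\in\Z_{>0}\times\Lambda$, let $A^\gamma(\kk)$ be the set of elements of $A_k(\kk)$ with leading term $z^\xi$, and put $A^\gamma=A^\gamma(\C)$. The first step is to compare Newton polytopes within these sets. The lemma below is a relative of valuative independence, which was proved for cluster theta functions in~\cite{CMMM} and for Calabi--Yau varieties in~\cite{BL}. The use of Frobenius splitting to control leading terms appears in~\cite{Knu}.

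\begin{lemma}\label{intersect}
Let $f\in A^\gamma$ and $f'\in A^{N\gamma}$ with $N\ge1$. Then there exists $h\in A^\gamma$ such that $\New h\subset\New f\cap\frac1N\New f'$.
\end{lemma}

\begin{proof}
We first prove the same statement over a residue field $\kk$. Among the elements of $A^\gamma(\kk)$ whose Newton polytope lies in $\New f$, choose $h$ with an inclusion-minimal Newton polytope. For a power $q>N$ of $|\kk|$ put
\[
h_q=\varphi_q(h^{q-N}f').
\]
Since $h^{q-N}f'\in A^{q\gamma}(\kk)$, we have $h_q\in A^\gamma(\kk)$. Moreover,
\begin{equation}\label{minkowski}
\New h_q\subset\Big(1-\frac Nq\Big)\New h+\frac1q\New f'.
\end{equation}
The right-hand side tends to $\New h$ as $q\to\infty$, so for large $q$ all of its lattice points lie in $\New h$. For such $q$, minimality gives $\New h_q=\New h$. Taking the maximum of an arbitrary linear form $w$ on both sides of~\eqref{minkowski}, we get
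\[
N\max_{\New h}w\le\max_{\New f'}w.
\]
Hence $N\New h\subset\New f'$.

We now pass to $\C$. For a bounded set $U$, the existence of an element of $A^\gamma(\kk)$ with exponents in $U$ amounts to the solvability of an inhomogeneous linear system over $\oo$ in finitely many unknowns. Consider the three systems that correspond to the pairs
\[
(\gamma,\New f),\qquad (N\gamma,\New f'),\qquad (\gamma,\New f\cap\tfrac1N\New f').
\]
In each of their coefficient matrices and augmented matrices, pick a nonzero minor of the largest possible size. Choose a residue field $\kk$ in which the product of these minors is nonzero. All six ranks are the same over $\C$ and over $\kk$, so each system is solvable over $\kk$ exactly when it is solvable over $\C$. The first two are solvable by assumption. By the previous paragraph the third is solvable over $\kk$, and hence over $\C$.
\end{proof}

Put $\Omega=\R_{>0}\times C$. By~(i), the set $A^\gamma$ is nonempty for every lattice point $\gamma\in\Omega$. Let $\Pi(\gamma)$ be inclusion-minimal among the Newton polytopes of its elements. Lemma~\ref{intersect} with $N=1$ shows that $\Pi(\gamma)$ is contained in the Newton polytope of every element of $A^\gamma$. Further,
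\begin{equation}\label{sublinear}
\Pi(\gamma+\gamma')\subset\Pi(\gamma)+\Pi(\gamma'),\qquad \Pi(N\gamma)=N\Pi(\gamma)\quad\text{for $N\ge1$}.
\end{equation}
Indeed, the first relation is obtained by multiplying polynomials, and it implies $\Pi(N\gamma)\subset N\Pi(\gamma)$. The opposite inclusion is Lemma~\ref{intersect} applied to $f'$ with $\New f'=\Pi(N\gamma)$.

Call a function $H$ on the lattice points of a convex cone {\it sublinear\/} if $H(\gamma+\gamma')\le H(\gamma)+H(\gamma')$ and $H(N\gamma)=NH(\gamma)$ for integers $N\ge1$. The next lemma is a local version of Thurston's theorem on norms with integer values~\cite{Thu}. The proof adapts that of de la Salle~\cite{dlS}.

\begin{lemma}\label{thurston}
Let $\Omega\subset\R^r$ be an open convex cone, $H\colon\Omega\cap\Z^r\to\Z$ a sublinear function, and $\Sigma$ the cone generated by $\gamma_1,\dots,\gamma_s\in\Omega\cap\Z^r$. Then on the nonzero lattice points of $\Sigma$ the function $H$ is the maximum of finitely many integral linear forms.
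\end{lemma}

\begin{proof}
Fix $e\in\Omega\cap\Z^r$. For $v\in\Z^r$, the integers $a_j(v)=H(v+je)-jH(e)$ are defined for large $j$ and do not increase with $j$. They are bounded below, because
\[
a_j(v)+a_j(-v)\ge H(2je)-2jH(e)=0.
\]
Let $H^e(v)$ be their eventual value. The relations $a_{2j}(v+v')\le a_j(v)+a_j(v')$ and $a_{Nj}(Nv)=Na_j(v)$ show that $H^e$ is a sublinear function on the whole of $\Z^r$. Besides,
\[
H^e\le H\ \text{ on $\Omega\cap\Z^r$},\qquad H^e(0)=0,\qquad H^e(v+e)=H^e(v)+H(e).
\]
If $\Omega=\R^r$ and $H$ satisfies an identity $H(v+e')=H(v)+c$ for all $v$, then $H^e$ satisfies it too.

Given $\gamma\in\Omega\cap\Z^r$, apply this operation with $e=\gamma$ and then successively with the standard basis vectors $e_1,\dots,e_r$. The result is an integral linear form $\lambda_\gamma$ such that $\lambda_\gamma\le H$ on $\Omega\cap\Z^r$ and $\lambda_\gamma(\gamma)=H(\gamma)$.

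It suffices to show that the forms $\lambda_\gamma$ with $0\ne\gamma\in\Sigma\cap\Z^r$ have bounded coefficients. Replacing the $\gamma_j$ by multiples, we may assume that all $\gamma_j\pm e_i$ lie in $\Omega$. Fix one linear form $\lambda\le H$, and write $\gamma=\sum t_j\gamma_j$ with $t_j\ge0$. Since $\lambda_\gamma(\gamma)=H(\gamma)\ge\lambda(\gamma)$, we have
\[
\pm\lambda_\gamma(e_i)\sum_jt_j=\sum_jt_j\lambda_\gamma(\gamma_j\pm e_i)-\lambda_\gamma(\gamma)
\le\sum_jt_j\big(H(\gamma_j\pm e_i)-\lambda(\gamma_j)\big).
\]
Division by $\sum t_j>0$ gives a bound on $|\lambda_\gamma(e_i)|$ that does not depend on $\gamma$.
\end{proof}

To finish the proof of the theorem, define $Q$ by finitely many inequalities $w_i\le b_i$ with integral linear forms $w_i$ and integers $b_i$. Let $H_i(\gamma)$ be the maximum of $w_i$ on the lattice polytope $\Pi(\gamma)$. The functions $H_i$ take integer values and are sublinear by~\eqref{sublinear}. Choose a rational polytope $Q'$ with $Z\subset Q'\subset C$, for instance the convex hull of finitely many small rational cubes that cover $Z$. By~(ii) and the definition of $\Pi$, a lattice point $\xi$ belongs to $\ini R_k$ if and only if
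\[
\xi\in kQ'\qquad\text{and}\qquad H_i(k,\xi)\le kb_i\ \text{ for all $i$}.
\]
By Lemma~\ref{thurston} applied to the cone over $\{1\}\times Q'$, these conditions are equivalent to finitely many nonstrict homogeneous linear inequalities in $(k,\xi)$ with rational coefficients. This gives~\eqref{polytopal}.
\end{proof}

Condition~(ii) cannot be omitted.

\begin{example}
Order $\Z^2$ by a linear form $\ell$ of irrational slope. Let $Q=[-1,1]^2$, and let each $A_k$ consist of the Laurent polynomials invariant under $z\mapsto z^{-1}$. This sequence is split, and~(i) holds for $C=\{\ell>0\}$. However, $\ini R_k$ is the set of lattice points of $k(Q\cap\{\ell\ge0\})$. This polygon has an irrational side, so $R$ is not polytopal.
\end{example}

\section{Hilbert schemes of admissible surfaces}\label{hilb}

\subsection{The surfaces and the order}\label{admissible}
Let $X\supset T$ be a smooth projective toric surface, and let $p_1,\dots,p_r$, $r\ge0$, be distinct points of $X\setminus T$ that are not fixed by $T$. Let $S'$ be the blow-up of $X$ at these points, with exceptional curves $F_1,\dots,F_r$. Suppose that there exists a Laurent polynomial $g\in\C[M]$ such that
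\begin{equation}\label{star}
\text{$0$ is a vertex of $\New g$}\qquad\text{and}\qquad \ord_{F_j}g>0\ \text{ for all $j$}.
\end{equation}
A smooth projective surface $S$ is called {\it admissible\/} if there is a birational morphism $S'\to S$ from a surface of this kind. Toric surfaces are admissible, with $r=0$ and $g=1$.

\begin{example}
The blow-up of $\PP^2$ at any number of distinct points $(0,a_j)$ and $(b_l,0)$ with $a_j,b_l\ne0$ is admissible. One can take $g=\prod_j(y-a_j)\prod_l(x-b_l)$.
\end{example}

\begin{example}\label{delpezzo}
A del Pezzo surface of degree four is the blow-up of $\PP^2$ at points $p_1,\dots,p_5$, no three of which are collinear. Choose coordinates in which the lines $p_1p_5$, $p_2p_5$ and $p_3p_4$ are $\{x=0\}$, $\{y=0\}$ and the line at infinity. Then $p_5$ is fixed by $T$ and the other four points are not. Let $X$ be the blow-up of $p_5$.

Write $p_2=(b,0)$, let $l_{ij}(x,y)=0$ be the equation of the line $p_ip_j$, and put
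\[
g=\frac{l_{12}^2\,l_{23}\,l_{24}\,(x-b)}{xy^4}.
\]
The numerator and the denominator define plane quintics. At $p_1,p_2,p_3,p_4$ the first has multiplicities at least $2,5,1,1$, and the second has multiplicities $1,4,0,0$. So $g$ vanishes along $F_1,\dots,F_4$. None of the lines $p_1p_2$, $p_2p_3$, $p_2p_4$ passes through the point $p_1p_5\cap p_3p_4$, so $l_{12}$, $l_{23}$, $l_{24}$ all involve $y$. Hence the leading monomial of the numerator for the lexicographic order with $y\succ x$ is $xy^4$, and~\eqref{star} holds.

Every del Pezzo surface of higher degree is a blow-down of one of degree four. Thus all del Pezzo surfaces of degree at least four are admissible.
\end{example}

Given $g$ as in~\eqref{star}, choose a linear form $\ell$ on $M_\R$ that is injective on $M$ and negative on all nonzero exponents of $g$. After rescaling $\ell$ and possibly replacing $x$ by $x^{-1}$, we have $\ell(a,b)=a+\alpha b$ with $\alpha$ irrational. Order $\Lambda=M^n$ by the rule
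\begin{equation}\label{order}
\xi\prec\xi'\iff\big(\ell(\xi_1),\dots,\ell(\xi_n)\big)<_{\rm lex}\big(\ell(\xi'_1),\dots,\ell(\xi'_n)\big).
\end{equation}

Let $L=D_n+dE$ be a line bundle on $S^{[n]}$ with $d\ge0$. By Proposition~\ref{sections}, its section ring does not change if we replace $S$ by $S'$ and $D$ by its pullback. Since $T$ has trivial Picard group, we may then move $D$ off $T$ by a linear equivalence. In this way the spaces $H^0(S^{[n]},kL)$ are realized inside $\C[\Lambda]$.

\begin{theorem}\label{main}
Let $S$ be an admissible surface, $D$ any divisor on $S$, and $d\ge1$. Then the section ring of $L=D_n+dE$ is polytopal with respect to the order~\eqref{order}. In particular, $(S^{[n]},L)$ has a normal toric degeneration for every ample line bundle $L$.
\end{theorem}

The second assertion follows from the first by Proposition~\ref{rees}. In the rest of this section we deduce the first from Theorem~\ref{criterion}.

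\subsection{The split sequence}
Since $D$ is a combination of the strict transforms of the toric boundary curves and of the $F_j$, there are a rational polygon $P\subset M_\R$, possibly degenerate or empty, and integers $c_j$ such that $H^0(S',kD)$ consists of the Laurent polynomials with exponents in $kP$ and with order at least $kc_j$ along each $F_j$.

For each $j$, choose monomial coordinates $s,w$ on $T$ such that $p_j$ is the point $(0,a_j)$ of the chart $\Spec\C[s,w^{\pm1}]\subset X$. A Laurent polynomial $\sum_is^if_i(w)$ has order at least $c$ along $F_j$ if and only if $(w-a_j)^{c-i}$ divides $f_i$ for all $i<c$. Denote by $s_1,w_1$ these coordinates on the first factor of $T^n$; they depend on $j$.

Let $\oo=\Z[\frac12,a_1^{\pm1},\dots,a_r^{\pm1}]$, and let $\kk$ be $\C$ or a residue field of $\oo$. Define $A_k(\kk)$ as the space of $f\in\kk[\Lambda]$ such that

(a) $\sigma f=\sgn(\sigma)^{kd}f$ for all $\sigma\in\Sn$;

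(b) $f\in I_{il}^{kd}$ for all $i<l$, where $I_{il}=(x_i-x_l,\,y_i-y_l)$;

(c) for each $j$ and each $i<kc_j$, the coefficient of $s_1^i$ in $f$ is divisible by $(w_1-a_j)^{kc_j-i}$.

\noindent
By~(a), condition~(c) then holds in each of the $n$ points. So Proposition~\ref{sections} identifies $H^0(S^{[n]},kL)$ with the space $R_k$ of Theorem~\ref{criterion} for $Q=P^n$.

The following statement is an explicit instance of the Frobenius splitting of Hilbert schemes of points found by Kumar and Thomsen~\cite{KT}.

\begin{proposition}\label{issplit}
The sequence $(A_k)$ is split.
\end{proposition}

\begin{proof}
Condition~(b) says that after the substitution $x_i=x_l(1+\epsilon_1)$, $y_i=y_l(1+\epsilon_2)$, the expansion of $f$ has no terms of degree less than $kd$ in $\epsilon_1,\epsilon_2$. Condition~(c) is expressed in the same way through $w_1=a_j(1+\epsilon)$. So (a)--(c) are linear equations over $\oo$. They are clearly compatible with products.

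Let $\kk$ be a residue field, $q$ a power of $|\kk|$, and $f\in A_{qk}(\kk)$. The map $\varphi_q$ commutes with $\Sn$ and $q$ is odd, so $\varphi_q(f)$ satisfies~(a). The coefficient of $s_1^i$ in $\varphi_q(f)$ is obtained by applying $\varphi_q$ to the coefficient of $s_1^{qi}$ in $f$. For $i<kc_j$ the latter is divisible by $(w_1-a_j)^{q(kc_j-i)}$, so~(c) follows from~\eqref{projection}.

To prove~(b), put $I=I_{il}$ and $m=kd$. If $a+b=qm$, then $\lfloor a/q\rfloor+\lfloor b/q\rfloor\ge m-1$. Hence each generator $(x_i-x_l)^a(y_i-y_l)^b$ of $I^{qm}$ is divisible by the $q$th power of an element of $I^{m-1}$, and~\eqref{projection} gives $\varphi_q(f)\in I^{m-1}$. The transposition $(i\,l)$ acts trivially on $\kk[\Lambda]/I$ and changes the sign of both generators of $I$. Therefore it acts on $I^{m-1}/I^m$ by $(-1)^{m-1}$. It multiplies $\varphi_q(f)$ by $(-1)^m$, and the characteristic is odd, so $\varphi_q(f)\in I^m$.
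\end{proof}

\subsection{The leading exponents}
We check conditions~(i) and~(ii) of Theorem~\ref{criterion} for the open cone
\[
C=\{\xi\in\Lambda_\R:\ \ell(\xi_1)>\ell(\xi_2)>\dots>\ell(\xi_n)\}.
\]

\begin{proposition}\label{fill}
For every $k\ge1$, each $\xi\in C\cap\Lambda$ is the leading exponent of an element of $A_k$.
\end{proposition}

\begin{proof}
Put $m=kd\ge1$. Since $\ell(M)$ is dense in $\R$, there exists $u\in M$ with $\ell(u)>0$ and $(m-1)\ell(u)<\ell(\xi_i-\xi_{i+1})$ for all $i<n$. Then the vectors $\eta_i=\xi_i-(m-1)(n-i)u$ satisfy $\ell(\eta_1)>\dots>\ell(\eta_n)$. Consider
\[
f=\det\big(z_l^{\eta_i}\big)_{i,l=1}^n\cdot\prod_{i<l}\big(z_i^u-z_l^u\big)^{m-1}\cdot\prod_{i=1}^ng(z_i)^N.
\]
The leading exponents of the three factors have $i$th components $\eta_i$, $(m-1)(n-i)u$ and $0$, so $\ini f=\xi$. The polynomial $f$ is a product of $m$ alternating polynomials and a symmetric one, so it satisfies~(a) and~(b). By~\eqref{star}, it satisfies~(c) when $N$ is large.
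\end{proof}

For a linear form $v$ on $M_\R$ and a nonzero $h\in\C[M]$, let $\wid_vh$ be the length of the segment $v(\New h)$. This quantity is additive under multiplication. Denote by $\beta$ the form $(a,b)\mapsto b$, and fix $\rho>0$ not smaller than the length of $\beta(P)$. Since $\alpha$ is irrational, Dirichlet's theorem provides coprime integers $\mu,\nu$ with
\begin{equation}\label{dirichlet}
\nu\ge4\rho,\qquad |\nu\alpha-\mu|<1/\nu.
\end{equation}

\begin{proposition}\label{gap}
If $\xi\in\ini R_k$, then $\ell(\xi_i-\xi_{i+1})\ge k/(2\nu)$ for all $i<n$.
\end{proposition}

\begin{proof}
Let $\xi=\ini f$ with $f\in R_k$. Let $\bar f$ be the sum of those terms of $f$ whose exponents $m$ satisfy
\[
m_i+m_{i+1}=\xi_i+\xi_{i+1},\qquad m_l=\xi_l\ \text{ for $l\ne i,i+1$}.
\]
It is a homogeneous component of $f$ for a grading in which $I_{i,i+1}$ is homogeneous, so $\bar f\in I_{i,i+1}^{kd}$. In $\bar f$ put $z_i=z$, and $z_l=(1,1)$ for $l\ne i$. An exponent of $\bar f$ is determined by $m_i$, so the result is a nonzero $h\in\C[M]$. It has multiplicity at least $kd$ at the point $(1,1)$, and $\New h\subset kP$.

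Every exponent $m$ of $\bar f$ satisfies $\ell(m_i)\le\ell(\xi_i)$, because $m\preceq\xi$. By~(a), interchanging $m_i$ and $m_{i+1}$ again gives an exponent of $\bar f$. Hence $\ell(m_{i+1})\le\ell(\xi_i)$, that is, $\ell(m_i)\ge\ell(\xi_{i+1})$. Consequently,
\begin{equation}\label{thin}
\wid_\ell h\le\ell(\xi_i-\xi_{i+1}).
\end{equation}

Now put $u=(-\mu,\nu)$ and $v(a,b)=\nu a+\mu b$. The binomial $z^u-1$ generates the ideal of the subtorus parametrized by $(t^\nu,t^\mu)$. Write $h=(z^u-1)^eh_1$ with $h_1$ not divisible by $z^u-1$. Then $e\nu\le\wid_\beta h\le k\rho$. The Laurent polynomial $h_1(t^\nu,t^\mu)$ is nonzero and vanishes to order at least $kd-e$ at $t=1$. Its exponents lie in a segment of length $\wid_vh_1=\wid_vh$. Since $v=\nu\ell+(\mu-\nu\alpha)\beta$, we obtain from~\eqref{dirichlet} that
\[
kd\le e+\wid_vh\le\frac{k\rho}{\nu}+\nu\wid_\ell h+\frac{k\rho}{\nu}\le\nu\wid_\ell h+\frac k2.
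\]
As $d\ge1$, the claim follows from~\eqref{thin}.
\end{proof}

Thus~(ii) holds for the compact set
\[
Z=\{\xi\in Q:\ \ell(\xi_i-\xi_{i+1})\ge1/(2\nu)\ \text{ for all $i<n$}\}\subset C.
\]
By Propositions~\ref{issplit} and~\ref{fill}, the other assumptions of Theorem~\ref{criterion} hold as well. This proves Theorem~\ref{main}.

\section{Hilbert schemes of arbitrary surfaces}\label{rational}

If the polarization is not prescribed, the toric case of Theorem~\ref{main} leads to a complete answer.

\begin{theorem}\label{classification}
Let $S$ be a smooth complex projective surface and $n\ge2$. Then $S^{[n]}$ has a normal toric degeneration if and only if $S$ is rational. In that case some ample line bundle on $S^{[n]}$ has a polytopal section ring.
\end{theorem}

\begin{proof}
Suppose that $Y=S^{[n]}$ degenerates to a normal toric variety $Y_0$. Since $H^1(Y_0,\OO)=0$, semicontinuity gives $h^1(S,\OO)=h^1(Y,\OO)=0$. Let $L$ be the restriction to $Y$ of a relatively ample line bundle. By flatness, its Hilbert polynomial is the Ehrhart polynomial of a lattice polytope of dimension $2n$. The coefficient of $k^{2n-1}$ in such a polynomial is half the lattice volume of the boundary, so it is positive. By Riemann--Roch, $K_Y\cdot L^{2n-1}<0$, and hence $2K_Y$ has no nonzero sections. Since $K_Y=(K_S)_n$, Proposition~\ref{sections} shows that $2K_S$ has none either. By Castelnuovo's criterion, $S$ is rational.

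Conversely, let $S=S_r\to\dots\to S_0$ be a sequence of blow-ups at points $p_j\in S_{j-1}$, where $S_0\supset T$ is the plane or a Hirzebruch surface. Only finitely many fans arise from that of $S_0$ by at most $r$ blow-ups at $T$-fixed points. Choose a nontrivial one-parameter subgroup $\lambda$ of $T$ that is not parallel to any of their rays. On each of the corresponding toric surfaces, $\lambda$ and $T$ have the same fixed points.

We construct smooth projective $\C^*$-equivariant families $\cS_j\to\AA^1$ whose fiber over $1$ is $S_j$ and whose fiber over $0$ is one of these toric surfaces, acted on through $\lambda$. Start with $\cS_0=S_0\times\AA^1$ and the action $\tau(p,t)=(\lambda(\tau)p,\tau t)$. The orbit of $p_j$ in $\cS_{j-1}$ extends by properness to an invariant section. Its value at $0$ is fixed by $\lambda$, hence by $T$. Let $\cS_j$ be the blow-up of this section. Denote by $X_t$ the fibers of $\cS_r$, so that $X_1=S$ and $X_0$ is toric.

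Choose an ample line bundle $L_0$ on $X_0^{[n]}$ such that the higher cohomology of $kL_0$ vanishes for all $k\ge1$. It has the form $(D^0)_n+dE$ with $d\ge1$, where $D^0$ is a combination of the pullback of a $T$-invariant divisor on $S_0$ and of the total transforms of the $r$ exceptional curves. The same combination defines an invariant divisor $\mathcal D$ on $\cS_r$ that contains no fiber. Let $D^t$ be its restriction to $X_t$. The bundles $L_t=(D^t)_n+dE$ are the restrictions of one line bundle on the relative Hilbert scheme, and all pairs $(X_t^{[n]},L_t)$ with $t\ne0$ are isomorphic. Hence $L_1$ is ample, and the dimension of $R_k^t=H^0(X_t^{[n]},kL_t)$ does not depend on $t$.

Through the morphisms $X_t\to S_0$, all $R_k^t$ are subspaces of $\C[\Lambda]$. Put $\omega(m)=\langle\lambda,m_1+\dots+m_n\rangle$. Given a nonzero $f=\sum c_mz^m\in R_k^1$, let $\omega_f$ be the largest value of $\omega$ on its exponents, and put
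\[
f_t=\sum_m t^{\omega_f-\omega(m)}c_mz^m.
\]
By equivariance, $f_t\in R_k^t$ for $t\ne0$. We claim that $f_0\in R_k^0$. The symmetry and the vanishing along the diagonals required in Proposition~\ref{sections} pass to the limit. Next, fix $z_2,\dots,z_n\in T$ and view $f_t$ as a rational function of $(z_1,t)$ on $\cS_r$. It has no pole along the irreducible fiber $X_0$, so it is a section of $k\mathcal D$, and it restricts to a section of $kD^0$. This proves the claim.

Let $\prec$ be an order~\eqref{order} for the toric surface $X_0$. Let $\prec'$ compare exponents first by $\omega$ and then by $\prec$. Then $\ini_{\prec'}f=\ini_\prec f_0$, so $\ini_{\prec'}R_k^1\subset\ini_\prec R_k^0$. These sets have the same cardinality and therefore coincide. By Theorem~\ref{main} for $X_0$, the section ring of $L_1$ is polytopal with respect to $\prec'$, and Proposition~\ref{rees} completes the proof.
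\end{proof}

\begin{remark}
Let $L$ be an ample bundle as in Theorem~\ref{main} or Theorem~\ref{classification}, replaced by a multiple whose section ring is generated in degree one. The leading exponent defines a valuation with one-dimensional leaves and a finitely generated value semigroup. By~\cite[Theorem~B]{HK}, the manifold $S^{[n]}$ with a Fubini--Study form of $L$ carries a completely integrable system in the following sense: there are $2n$ continuous functions that are differentiable, independent and Poisson commuting on a dense open set, and their joint image is the polytope $\Delta$.
\end{remark}

\section{Symmetric powers}\label{sympow}

For $d=0$ and $D$ ample, the section ring of $D_n+dE$ is that of an ample line bundle on $S^{(n)}$. The proof of Proposition~\ref{gap} breaks down in this case. For $n\ge3$ no other choice of order can repair it, so the assumption $d\ge1$ in Theorem~\ref{main} is necessary.

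\begin{theorem}\label{nosym}
If $S$ is a smooth complex projective surface and $n\ge3$, then $S^{(n)}$ has no normal toric degeneration.
\end{theorem}

\begin{proof}
Suppose that $\cY\to\AA^1$ is such a degeneration, with fibers $Y_t$. The total space is normal because all fibers are normal. Let $\cW$ be its normalization in the field $\C(S^n)(t)$, so that $\cW\to\cY$ is a Galois cover with group $\Sn$. The ramification index along $Y_0$ divides $n!$, and $t$ is a local parameter at the generic point of $Y_0$. Make the base change $t\mapsto t^{n!}$, which gives another degeneration with the same central fiber. By Abhyankar's lemma, the new cover is unramified at the generic point of $Y_0$.

The group $\Sn$ acts freely on $S^n$ outside a subset of codimension two, so $\cW\to\cY$ is now unramified in codimension one. By purity of the branch locus, it is an \'etale $\Sn$-torsor over the regular locus of $\cY$. This locus contains the smooth loci of all fibers. Let $W_0$ be the restriction of the torsor to the smooth locus of $Y_0$.

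We show that $W_0$ is connected. Embed $\cY$ in $\PP^N\times\AA^1$ and intersect the fibers with a fixed general linear subspace of codimension $2n-1$. Since $Y_0$ and $Y_1$ are normal, the resulting curves $C_0$ and $C_1$ are smooth and lie in the smooth loci of the fibers. So over a Zariski open set $V\subset\AA^1$ containing $0$ and $1$, the curves $C_t$ form a smooth projective family inside the regular locus of $\cY$. Their preimages in $\cW$ also form a smooth projective family over $V$, and hence all have the same number of connected components. The preimage of $C_1$ in $S^n$ is connected by Bertini's theorem, so the preimage of $C_0$ is connected. It meets every component of $W_0$, which proves the claim.

Being smooth and connected, $W_0$ is irreducible. It therefore stays connected over the open torus of $Y_0$. Thus $\Sn$ is a quotient of the fundamental group $\Z^{2n}$ of this torus, which is impossible for $n\ge3$.
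\end{proof}

\begin{remark}
Our results do not decide whether $S^{(2)}$ can have a normal toric degeneration, or whether the conclusion of Theorem~\ref{main} holds for del Pezzo surfaces of degree at most three. The proof of Theorem~\ref{criterion} also does not give a closed formula for the facets of $\Delta$.
\end{remark}

\end{document}
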